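# The tagged particle in symmetric exclusion: an invariance principle out of equilibrium and from a fixed configuration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a specified particle in the finite-range symmetric exclusion process on $\mathbb Z^d$, $d\ge2$, converges under diffusive scaling to a diffusion driven by the hydrodynamic density. The initial configuration may be deterministic. This solves the nonequilibrium tagged particle problem for this model when the density stays away from $0$ and $1$. As a special case it gives, for $d\ge2$, the quenched invariance principle asked for by Kipnis and Varadhan in 1986.

## 1. Introduction

### 1.1 The result

Fix $d\ge2$ and a symmetric $p:\mathbb Z^d\to[0,\infty)$ with $p(0)=0$, whose support is finite and generates $\mathbb Z^d$. Call $b=\{x,y\}$ an *edge* if $p_b=p(y-x)>0$. Each edge rings at rate $p_b$. The configuration $\xi\in\{0,1\}^{\mathbb Z^d}$ then becomes $\xi^b$, in which the values at $x$ and $y$ are exchanged. If exactly one endpoint is occupied, that particle jumps; otherwise no particle moves. Let $X_t$ be the position of the particle initially at the origin.

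Let $\nu_\rho$ be the Bernoulli product measure, $\nu^*_\rho=\nu_\rho(\cdot\mid\eta(0)=1)$, and $\tau_z\xi=\xi(\cdot+z)$. The bulk diffusion matrix is $D=\frac12\sum_zp(z)zz^{\mathsf T}$. The self-diffusion matrix $S(\rho)$ is defined by
$$
\theta\cdot S(\rho)\theta=\tfrac12\inf_\phi E_{\nu_\rho^*}\Big[\sum_zp(z)(1-\eta(z))\big(\theta\cdot z+\phi(\tau_z\eta^{\{0,z\}})-\phi(\eta)\big)^2+\sum_{b\not\ni0}p_b\big(\phi(\eta^b)-\phi(\eta)\big)^2\Big],
$$
where $\phi$ runs over local functions.

**Theorem 1.** Let $\xi^N$ be deterministic configurations with $\xi^N(0)=1$. Assume:

* **(H1)** For some measurable $\rho_0$, we have $N^{-d}\sum_xG(x/N)\xi^N(x)\to\int G\rho_0$ for every $G\in C_c(\mathbb R^d)$.
* **(H2)** There are $\delta>0$ and positive integers $k_N=o(\sqrt N)$ such that, for large $N$, every cube of side $k_N$ in $[-N^2,N^2]^d$ has particle density in $[\delta,1-\delta]$.

Let $\rho(t,u)$ be the bounded solution of $\partial_t\rho=\nabla\cdot D\nabla\rho$ with initial value $\rho_0$. Start the process from $\xi^N$. Then $(X_{tN^2}/N)_{t\ge0}$ converges in law, in the Skorokhod space, to the diffusion started at $0$ with generator
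$$
\mathcal A_tG=\nabla\cdot\big(S(\rho)\nabla G\big)+\big(S(\rho)-D\big)\nabla\log\rho\cdot\nabla G .
$$
This diffusion is the unique (in law) continuous process with $x_0=0$ that solves the martingale problem for $\mathcal A_t$ on $t>0$.

**Corollary 2.**

(a) *Local equilibrium.* Let $\rho_0:\mathbb R^d\to[\delta,1-\delta]$ be continuous almost everywhere. Occupy the origin, and occupy each other site $x$ independently with probability $\rho_0(x/N)$. The conclusion of Theorem 1 holds for almost every sequence of initial configurations, and hence also after averaging over them.

(b) *Quenched invariance principle.* Let $0<\rho<1$. For $\nu_\rho^*$-almost every initial configuration, $X_{tN^2}/N$ converges to Brownian motion with covariance $2S(\rho)t$. The same holds for every periodic configuration of density $\rho$.

Indeed, in the random cases Hoeffding's inequality and the Borel–Cantelli lemma give (H1) and (H2) almost surely, with $k_N=\lfloor N^{1/3}\rfloor$ and a smaller $\delta$.

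Theorem 1 does not cover $d=1$, or profiles that approach $0$ or $1$.

### 1.2 Previous results

Kipnis and Varadhan [KV] proved the invariance principle for the stationary process, started from $\nu_\rho^*$. They asked whether it holds for almost every initial configuration [KV, Remark 1.10]. Giunti, Gu and Mourrat [GGM] proved heat kernel bounds in equilibrium and recorded the question as open.

Out of equilibrium, the generator $\mathcal A_t$ comes from the work of Quastel [Q] and Rezakhanlou [R]; see also [QRV]. Those results describe a particle chosen at random, or a positive fraction of the particles. They say nothing about a specified particle.

For a specified particle, nonequilibrium limit theorems were proved for:

* nearest-neighbour exclusion in $d=1$, by Jara and Landim [JL];
* mean-zero zero-range processes in $d=1$, by Jara, Landim and Sethuraman [JLS];
* exclusion with long jumps, by Jara [J], who posed the finite-range case as an open problem.

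The paper [JLS] identifies two obstacles. The absence of a spatial average confines its method to one dimension. In other models one must also handle a non-gradient current, again without a spatial average. Theorem 1 overcomes both. To my knowledge, both parts of Corollary 2 are new in every dimension $d\ge2$.

### 1.3 Method and cited inputs

We recover a spatial average by hiding the label. An observer who sees only the unlabelled configurations at integer times gradually loses track of the tagged particle. Section 3 shows that at time $n$ the observer's posterior is spread over order $n^{d/2}$ particles. Section 4 combines this with a bound on the number of fast particles, and obtains tightness by an induction on scales. Sections 5 and 6 homogenize the equation for the conditional law of the tag.

Several ideas are borrowed:

* the interplay of $L^2$ decay, entropy and moments is Nash's [N];
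* conditioning a label on unlabelled data is in the spirit of Morris's chameleon process [M];
* degenerate weights are treated as in [ADS], and paths that move a tag using holes appear in [Q, GGM];
* we use the forward–backward decomposition [LZ], relative entropy [Y1, Ko], and stochastic two-scale convergence [ZP].

Besides textbook facts, the proof uses the following results, and two more stated in Section 7.

**(F1)** [L, Ch. VIII.1]. For symmetric exclusion from a deterministic configuration and a finite set $U$, we have $P(\xi_t\equiv1\text{ on }U)\le\prod_{x\in U}P(\xi_t(x)=1)$. The same holds with $0$ in place of $1$.

**(F2)** [Y2, LY]. For the uniform measure on configurations with a given number of particles in a cube of side $k$, we have $\operatorname{Ent}(f^2)\le C_dk^2\sum_bE[(f(\xi^b)-f(\xi))^2]$. The sum is over nearest-neighbour pairs in the cube.

**(F3)** $S$ is $C^\infty$ on $[0,1]$ [LOV1]. Local functions form a core in $L^2(\nu_\rho^*)$ for the generator of the environment $\tau_{X_t}\xi_t$ [KLO, Ch. 6].

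Throughout, $|\cdot|$ is the supremum norm, $B(x,R)$ is its closed ball, and $K$ is the range of $p$. Constants do not depend on $N$, which is large.

## 2. The unlabelled process

### 2.1 Reduction to a torus

Let $L$ be the power of two in $[N\log^2N,2N\log^2N)$. Restrict $\xi^N$ to $[-L/2,L/2)^d$ and run the process on the torus of side $L$. Displacements are measured after lifting to $\mathbb Z^d$.

It suffices to prove Theorem 1 for this process. A *stirring path* crosses every edge that rings at its current site, and is a random walk with rates $p$. Use the same clocks inside the box for both systems. By random walk tail bounds and a union bound, with probability tending to one no stirring path visits both $B(0,L/4)$ and $B(0,L/3)^c$ before time $TN^2$. On this event the configurations agree in $B(0,L/4)$, so the tagged particles agree until they leave $B(0,L/5)$. Since $L/N\to\infty$, convergence transfers to $\mathbb Z^d$.

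We work on the torus in Sections 2–4 and 6.

Put $t_0=k_N^2=o(N)$ and $\bar\xi_t(x)=E\xi_t(x)$. The function $\bar\xi$ solves the discrete heat equation. Every torus cube of side $2k_N$ contains a cube to which (H2) applies. Standard random walk estimates and the maximum principle therefore give $\delta_1>0$ such that
$$
\delta_1\le\bar\xi_t\le1-\delta_1,\qquad|\bar\xi_t(x)-\bar\xi_t(y)|\le C|x-y|t^{-1/2}\qquad(t\ge t_0).\tag{2.1}
$$
By (H1) and the local limit theorem, $\bar\xi_{tN^2}(\lfloor Nu\rfloor)\to\rho(t,u)$, and $N$ times its discrete gradient converges to $\nabla\rho$. Both limits are locally uniform in $t>0$ and $u$.

### 2.2 Good configurations

Let $R_z(\xi)$ be the least integer $R\ge1$ such that $B(z,R)$ contains both a particle and a hole. Set $W_z=\exp(R_z^{3/2})$.

**Lemma 3.** Let $\xi$ be a random configuration on $\mathbb Z^d$, or on a torus of side at least $2\ell$. Suppose every finite set $U$ is full with probability at most $(1-\delta_1)^{|U|}$, and empty with probability at most $(1-\delta_1)^{|U|}$. There is $A=A(d,\delta_1)$ such that, for every cube $Q$ of side $\ell$ and every $k$,
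$$P\Big(\sum_{z\in Q}W_z^d>A|Q|\Big)\le C_k\ell^{-k}.$$

*Proof.* Put $\epsilon_R=(1-\delta_1)^{(2R+1)^d}$ and $R_*=\lceil(\log\ell)^{3/5}\rceil$. The probability that some $z\in Q$ has $R_z>R_*$ is at most $2\ell^d\epsilon_{R_*}$. This decays faster than any power of $\ell$, since $3d/5>1$.

For $1\le R<R_*$, split $Q$ into residue classes modulo $2R+1$. Within a class the balls $B(z,R)$ are disjoint. Let $j=\lceil3|Q|\sqrt{\epsilon_R}+\log^2\ell\rceil$. The probability that at least $j$ of them are full is at most $(3|Q|\epsilon_R/j)^j\le\epsilon_R^{j/2}$, and likewise for empty balls. So outside an event of superpolynomially small probability,
$$
\sum_{z\in Q}W_z^d\le C|Q|+2\sum_{1\le R<R_*}\exp\big(d(R+1)^{3/2}\big)(2R+1)^d\big(3|Q|\sqrt{\epsilon_R}+\log^2\ell\big)\le A|Q|.
$$
The last step uses $3/2<d$ and $R_*^{3/2}=o(\log\ell)$. ∎

Let $\ell$ be the largest power of two with $\ell^{66d}\le N$. Call a torus configuration **good** if $\sum_QW_z^d\le A|Q|$ for every dyadic cube $Q$ of side $\ell$. The same bound then holds on all larger dyadic cubes. By (F1), (2.1) and Lemma 3, for every $k$,
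$$
P\big(\xi_n\text{ is good for all integers }n\in[t_0,L^2]\big)\ge1-C_kN^{-k}.\tag{2.2}
$$

### 2.3 Entropy

Let $\mu_t$ be the law of $\xi_t$, and $\bar\mu_t$ the product measure with means $\bar\xi_t$. Put $f_t=\mu_t/\bar\mu_t$ and
$$
\mathcal D_t=\sum_{\xi,b}p_b\,\bar\mu_t(\xi)\Big(\sqrt{f_t(\xi^b)}-\sqrt{f_t(\xi)}\Big)^2 .
$$
Write $\|\cdot\|_U$ for the total variation norm of the marginal on $U$.

**Lemma 4.** For $0<s<T$ and every finite set $U$,
$$
\int_s^T\sum_x\|\mu_{tN^2}-\bar\mu_{tN^2}\|_{x+U}\,dt=o(N^d),\qquad\int_s^T\mathcal D_{tN^2}\,dt=o(N^{d-2}).
$$

*Proof.* Let $\mathrm{Sh}$ denote Shannon entropy and $\mathsf s$ the binary entropy function. The relative entropy of $\mu_t$ with respect to $\bar\mu_t$ is $H_t=\sum_x\mathsf s(\bar\xi_t(x))-\mathrm{Sh}(\mu_t)$. Put
$$I_t=\sum_{\xi,b}p_b\Big(\sqrt{\mu_t(\xi^b)}-\sqrt{\mu_t(\xi)}\Big)^2 .$$
Since $\frac d{dt}\mathrm{Sh}(\mu_t)\ge I_t$, we have $\int_0^\infty I_t\,dt\le L^d$.

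Partition the torus into dyadic cubes $Q$ of side $k\asymp\sqrt N$, and let $n_Q$ be the number of particles in $Q$. Condition on all the $n_Q$ and tensorize (F2). A nearest-neighbour exchange is a product of boundedly many edge exchanges, so we obtain
$$
\mathrm{Sh}(\mu_t)\ge\sum_QE\log\binom{|Q|}{n_Q}-Ck^2I_t .
$$
We have $\log\binom nj\ge n\,\mathsf s(j/n)-\log(n+1)$, and $\operatorname{Var}n_Q\le|Q|$ by (F1). By (2.1) and concavity of $\mathsf s$, for $t\ge t_0$,
$$|Q|\,E\,\mathsf s(n_Q/|Q|)\ge|Q|\,\mathsf s(En_Q/|Q|)-C\ge\sum_{x\in Q}\mathsf s(\bar\xi_t(x))-C.$$
Thus $H_t\le Ck^2I_t+CL^dk^{-d}\log k$, and
$$
\int_{s/2}^TH_{tN^2}\,dt\le CL^dN^{-1}\log N.\tag{2.3}
$$
Superadditivity of relative entropy and Pinsker's inequality give
$$\sum_x\|\mu_t-\bar\mu_t\|_{x+U}\le C_U(L^dH_t)^{1/2}.\tag{2.4}$$
This proves the first claim.

For the second, put $\hat\xi_x=(\xi(x)-\bar\xi_t(x))/[\bar\xi_t(x)(1-\bar\xi_t(x))]$. For $b=\{x,y\}$ and $\Delta_b=\bar\xi_t(y)-\bar\xi_t(x)$,
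$$
\frac{\bar\mu_t(\xi^b)}{\bar\mu_t(\xi)}=(1+\Delta_b\hat\xi_x)(1-\Delta_b\hat\xi_y),\qquad\partial_t\log\bar\mu_t=\sum_x\hat\xi_x\,\partial_t\bar\xi_t(x).
$$
The generator $\mathcal L$ of $\xi_t$ is symmetric for counting measure, and $f\mathcal L\log f\le2\sqrt f\,\mathcal L\sqrt f$. Hence
$$
H_t'\le-\mathcal D_t+E\Big[\frac{\mathcal L\bar\mu_t}{\bar\mu_t}-\partial_t\log\bar\mu_t\Big]=-\mathcal D_t-\sum_{b=\{x,y\}}p_b\Delta_b^2\,E[\hat\xi_x\hat\xi_y].
$$
By (2.1) and (2.4), the last sum is at most $Ct^{-1}(L^dH_t)^{1/2}$ in absolute value. By (2.3), there is a time in $[sN^2/2,sN^2]$ at which $H\le CL^dN^{-1}\log N$. Integrating from that time gives
$$\int_{sN^2}^{TN^2}\mathcal D_t\,dt\le CL^d(N^{-1}\log N)^{1/2}=o(N^d).\qquad∎$$

## 3. The hidden label spreads diffusively

A *state* is a pair $(x,\xi)$ with $\xi(x)=1$, where $x$ is the position of the tag. In this section and in Section 4, up to Proposition 9, the process starts from an arbitrary state. The constants do not depend on that state.

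Because $d\ge2$, any two sites $v,w\ne y$ are joined by a self-avoiding path of at most $C|v-w|$ edges that avoids $y$. Indeed, two neighbours $y+z$ and $y+z'$ of $y$ are joined through $y+z+z'$ when $z,z'$ are not parallel. If they are parallel, pass through a third neighbour in another direction.

**Lemma 5.** Let $x\ne x'$ be occupied in $\xi$. Suppose that $B(x,R)$ contains $x'$ and a hole. Then some sequence of at most $CR$ rings, of edges in $B(x,CR)$, takes the state $(x,\xi)$ to $(x',\xi)$.

*Proof.* The values at two untagged sites $v,w$ can be exchanged with $C|v-w|$ rings, leaving everything else unchanged. To do this, take a path with edges $b_1,\dots,b_n$ that avoids the tag, and ring $b_1,\dots,b_n,b_{n-1},\dots,b_1$.

Let $x=x_0,\dots,x_j=x'$ be a shortest path. Bring the hole to $x_1$ by such an exchange, and let the tag jump there. Then exchange the now empty site $x_0$ with $x_2$, let the tag jump again, and continue. After at most $CR$ rings the state is $(x',\xi')$ for some $\xi'$.

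Each ring has moved at most one particle across one edge. Decompose the resulting integer flow into paths and cycles. This matches the sites where $\xi'>\xi$ with those where $\xi'<\xi$, with total distance at most $CR$. None of these sites is $x'$. Exchange each matched pair. ∎

### 3.1 The posterior

Let $\mathcal Y_n=\sigma(\xi_0,\xi_1,\dots,\xi_n)$, and define
$$
q_n(x)=P(X_n=x\bmod L\mid\mathcal Y_n),\qquad h_n=-\sum_xq_n(x)\log q_n(x).
$$
For $y$ occupied at time $n+1$, let $\alpha_n(y)$ be the position of that particle at time $n$. This is a bijection between the two occupied sets. Given the full past up to time $n$, the law of $(\xi_{n+1},\alpha_n)$ depends only on $\xi_n$. Therefore
$$q_{n+1}(y)=E[q_n(\alpha_n(y))\mid\mathcal Y_{n+1}].$$

For a function $v$ on the occupied sites of $\xi$, put
$$
\mathcal E_\xi(v;y)=E_\xi\big[\xi_1(y)\operatorname{Var}\big(v(\alpha_0(y))\mid\xi_1\big)\big],\qquad\mathcal E_\xi(v)=\sum_y\mathcal E_\xi(v;y).
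$$
Since $\alpha_n$ is a bijection, $\|q_n\|_2^2-\|q_{n+1}\|_2^2$ is the sum over $y$ of the conditional variances of $q_n(\alpha_n(y))$. Likewise $h_{n+1}-h_n$ is the sum of the conditional values of $\operatorname{Ent}(q_n(\alpha_n(y)))$, where $\operatorname{Ent}V=E[V\log V]-EV\log EV$. Using $\operatorname{Ent}V\ge\operatorname{Var}\sqrt V$, we get $h_{n+1}\ge h_n$ and
$$
E\big[\|q_n\|_2^2-\|q_{n+1}\|_2^2\,\big|\,\mathcal Y_n\big]=\mathcal E_{\xi_n}(q_n),\qquad E[h_{n+1}-h_n\mid\mathcal Y_n]\ge\mathcal E_{\xi_n}(\sqrt{q_n}).\tag{3.1}
$$

**Lemma 6.** Let $\xi$ be good and let $r\in[\ell,L]$ be a power of two. Then, with sums over occupied sites,
$$
\sum v^2\le Cr^2\mathcal E_\xi(v)+Cr^{-d}\Big(\sum|v|\Big)^2.\tag{3.2}
$$
If $0\le g\le1$, $\epsilon\le1$, and $\sum_Qg\le\epsilon|Q|$ for every dyadic cube $Q$ of side $r$, then
$$
\sum gv^2\le C\epsilon^{1/d}r^2\mathcal E_\xi(v)+C\epsilon\sum v^2.\tag{3.3}
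$$

*Proof.* We first show that, for $x,x',R$ as in Lemma 5,
$$
\mathcal E_\xi(v;x')\ge\exp\big(-CR\log(R+1)\big)\,(v(x)-v(x'))^2.\tag{3.4}
$$
Let $U$ be the set of endpoints of the edges used in that lemma, so $|U|\le CR$. Consider the rings during $[0,1]$ of edges meeting $U$. Let $E_0$ be the event that there are none, and $E_1$ the event that they are exactly the sequence of Lemma 5. Each event has probability at least $\exp(-CR\log(R+1))$ and is independent of the other clocks.

On both events, $\xi_1$ is the same function of the other clocks, and $\xi_1(x')=1$. But $\alpha_0(x')$ equals $x'$ on $E_0$ and $x$ on $E_1$. Any predictor of $v(\alpha_0(x'))$ based on $\xi_1$ therefore has mean square error at least $\frac12\min_iP(E_i)\,(v(x)-v(x'))^2$. This proves (3.4).

Let $\pi(z)$ be the particle nearest to $z$, with ties broken by a translation-covariant rule. Put $\tilde v=v\circ\pi$. For a nearest neighbour $z'$ of $z$, apply (3.4) with $x'=\pi(z)$, $x=\pi(z')$ and $R=2R_z+2$. With $\nabla$ the nearest-neighbour gradient, this gives
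$$
W_z^{-1}|\nabla\tilde v(z)|^2\le C(1+|z-\pi(z)|)^{-d-1}\,\mathcal E_\xi(v;\pi(z)).
$$
So the quantities $\mathcal E_Q=\sum_{z\in Q}W_z^{-1}|\nabla\tilde v(z)|^2$ satisfy $\sum_Q\mathcal E_Q\le C\mathcal E_\xi(v)$.

Let $v_Q$ be the mean of $\tilde v$ on $Q$. In normalized norms on $Q$, the Sobolev–Poincaré and Hölder inequalities give
$$
\|\tilde v-v_Q\|_{2d/(d-1)}^2\le Cr^2\|\nabla\tilde v\|_{2d/(d+1)}^2\le Cr^{2-d}\|W\|_d\,\mathcal E_Q\le Cr^{2-d}\mathcal E_Q .
$$
By Hölder's inequality again, summing over the occupied sites of $Q$,
$$
\sum_Q(v-v_Q)^2\le Cr^2\mathcal E_Q,\qquad\sum_Qg(v-v_Q)^2\le C\epsilon^{1/d}r^2\mathcal E_Q .
$$
At least half the sites of $Q$ have $R_z\le C$, so $Q$ contains at least $c|Q|$ particles. Since the mean over the particles minimizes the squared deviation, the first bound gives
$$\sum_Qv^2\le Cr^2\mathcal E_Q+Cr^{-d}\Big(\sum_Q|v|\Big)^2.$$
Summing over $Q$ proves (3.2). The first bound also gives $|Q|v_Q^2\le C\sum_Qv^2+Cr^2\mathcal E_Q$. Together with the second bound and $v^2\le2(v-v_Q)^2+2v_Q^2$, this proves (3.3). ∎

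Let $\zeta$ be the first integer $n\ge0$ at which $\xi_n$ is not good. It is a $(\mathcal Y_n)$-stopping time.

**Proposition 7.** For $\ell^4\le n\le L^2$, we have $E[\|q_n\|_2^2;\zeta>n]\le Cn^{-d/2}$.

*Proof.* Call the left side $y_n$. By (3.1) and (3.2),
$$y_{n+1}\le(1-cr^{-2})y_n+Cr^{-d-2}$$
for every power of two $r\in[\ell,L]$. Take $r$ comparable to a small constant times $\sqrt n$. This is allowed for $n\ge n_0$, where $n_0\le C\ell^2$, and yields $y_{n+1}\le(1-d/n)y_n+Cn^{-1-d/2}$. Since $(1-d/n)(1+1/n)^d\le1$, summation gives $n^dy_n\le n_0^d+Cn^{d/2}$. Finally, $n_0^d\le Cn^{d/2}$ when $n\ge\ell^4$. ∎

## 4. Displacement and tightness

### 4.1 Few particles are fast

**Lemma 8.** Let $1\le r\le t\le r^2$ and $r\le L$. For every configuration $\xi$ and every cube $Q$ of side $r$,
$$
\sum_{x\in Q:\,\xi(x)=1}P_{x,\xi}\Big(\sup_{s\le t}|X_s-X_0|>r\Big)\le C\,\frac t{r^2}\,|Q|.
$$

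*Proof.* Let $\mathcal N$ be the number of particles that start in $Q$ and move farther than $r$ by time $t$. We must bound $E_\xi\mathcal N$.

*Step 1: equilibrium.* Start from $\nu_{1/2}$. Let $\mathsf M^x$ be the displacement of the particle that starts at $x$, minus the time integral of its drift. This is a martingale. Put
$$l_x=\tfrac12\max(r,\operatorname{dist}(x,Q)),\qquad Y=\#\Big\{x:\sup_{s\le t}|\mathsf M^x_s|\ge l_x\Big\}.$$
The time-reversed process has the same law, and its particle trajectories are the reversed ones. Define $\hat{\mathsf M}$ and $\hat Y$ from it.

For a particle that goes from $x$ at time $0$ to $x'$ at time $t$, the drifts cancel in the identity
$$
2(X_s-X_0)=\mathsf M^x_s-\hat{\mathsf M}^{x'}_t+\hat{\mathsf M}^{x'}_{t-s},
$$
which holds away from jump times. If this particle is counted by $\mathcal N$, its maximal displacement is at least $2\max(l_x,l_{x'})$. It is therefore counted by $Y$ or by $\hat Y$. Thus $\mathcal N\le Y+\hat Y$, and $E\exp(\theta\mathcal N)\le E\exp(2\theta Y)$ for $\theta>0$.

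Condition on the initial configuration. Fix a set $U$ of particles, signed coordinate vectors $v_x$, and $0<\beta\le1$. Let $\sigma_x$ be the first time that $v_x\cdot\mathsf M^x\ge l_x$. Particles jump one at a time, with bounded rates and steps. Hence
$$\exp\Big(\beta\sum_{x\in U}v_x\cdot\mathsf M^x_{s\wedge\sigma_x}-C\beta^2|U|s\Big)$$
is a supermartingale. Take $\beta=cr/t$ with $c$ small, and sum over the choices of $v_x$. The probability that all particles of $U$ are counted by $Y$ is then at most $\prod_{x\in U}2d\exp(-\beta l_x/2)$.

Set $\theta=\beta r/16$, so that $2\theta\le\beta l_x/4$. Summing over $U$ and using $\beta\ge c/r$,
$$
\log E_{\nu_{1/2}}\exp(\theta\mathcal N)\le2d\sum_x\exp(-\beta l_x/4)\le Cr^d.\tag{4.1}
$$

*Step 2: arbitrary initial data.* Let $\mathcal I$ be the set of sites whose stirring path comes within distance $r+K$ of $Q$ by time $t$. This set depends only on the clocks, and $E|\mathcal I|\le Cr^d$ because $t\le r^2$. Given the clocks, $\mathcal N$ depends on the initial configuration only through its restriction to $\mathcal I$. So
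$$
\exp(\theta\mathcal N(\xi))\le2^{|\mathcal I|}\int\exp(\theta\mathcal N(\xi'))\,\nu_{1/2}(d\xi').
$$
Take logarithms and then expectations. Jensen's inequality and (4.1) give $\theta E_\xi\mathcal N\le Cr^d$. Since $\theta=cr^2/(16t)$, the lemma follows. ∎

### 4.2 Induction on scales

Define, with the supremum over all states and the maximum over integers,
$$
m(n)=\sup_{(x,\xi)}E_{x,\xi}\max_{k\le n\wedge\zeta}|X_k-X_0|,\qquad\lambda(n)=1+\frac{m(n)}{\sqrt n}.
$$
The function $m$ is nondecreasing and subadditive, and $m(n)\le Cn$.

**Proposition 9.** For $N\le n\le L^2$, we have $m(n)\le C\sqrt n$.

*Proof.* Put $\kappa=1/(4d)$. We first prove that
$$
\lambda(Mn)\le CM+CM^{-\kappa}\lambda(n)\log\big(M\lambda(n)\big)\tag{4.2}
$$
for integers with $n\ge\ell^4$, $M_0\le M\le n$ and $Mn\le L^2$. Here $M_0$ is a large constant.

*Step 1: the entropy produced.* Put $w=M\sqrt n\,\lambda(n)\ge m(Mn)$. Gibbs' inequality gives
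$$h_k\le w^{-1}\sum_xq_k(x)\operatorname{dist}(x,X_0)+d\log w+C.$$
At $k=Mn\wedge\zeta$, the first term has expectation at most $1$. Also
$$-h_n\le\log\|q_n\|_2^2\le n^{d/2}\|q_n\|_2^2-\tfrac d2\log n.$$
With Proposition 7, these bounds give
$$
\sum_{k=n}^{Mn-1}E[h_{k+1}-h_k;\zeta>k]=E[h_{Mn\wedge\zeta}-h_n;\zeta>n]\le C\log\big(M\lambda(n)\big).\tag{4.3}
$$

*Step 2: the number of fast time blocks.* Choose a power of two $r$ with
$$\tfrac14M^{1/2+\kappa}n<r^2\le M^{1/2+\kappa}n.$$
Then $\ell\le r\le L$ and $r\le2n\le r^2$. Let $g(x,\xi)=P_{x,\xi}(\sup_{s\le2n}|X_s-X_0|>r)$. By Lemma 8, inequality (3.3) applies to $g(\cdot,\xi)$ with $\epsilon=CM^{-1/2-\kappa}\le1$.

Let $B_j$ be the event that $\zeta>jn$ and $\max_{jn\le k\le(j+1)n}|X_k-X_{jn}|>2r$. Take $j\ge2$ and $(j-1)n\le k<jn$. On $B_j$, the tag moves farther than $r$ from $X_k$ during $[k,k+2n]$. Apply the Markov property, then (3.3) with $v=\sqrt{q_k}$, then (3.1):
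$$
P(B_j)\le E\Big[\sum_xq_k(x)g(x,\xi_k);\zeta>k\Big]\le C\epsilon+C\epsilon^{1/d}r^2E[h_{k+1}-h_k;\zeta>k].
$$
Average over $k$, sum over $j$, and use (4.3). Since $(\frac12+\kappa)(1-\frac1d)\le\frac12-\kappa$,
$$
\sum_{j=0}^{M-1}P(B_j)\le2+CM\epsilon+C\epsilon^{1/d}\frac{r^2}n\log(M\lambda(n))\le CM^{1/2-\kappa}\log(M\lambda(n)).
$$

*Step 3: the recursion.* Within block $j$, wait for the first integer time at which the tag is farther than $2r$ from $X_{jn}$, and apply the Markov property there. The overshoot is at most the largest of $n$ unit-time increments, whose expectation is at most $C\sqrt n$. So the maximal displacement in the block, stopped at $\zeta$, has expectation at most
$$2r+C\sqrt n+P(B_j)\,m(n).$$
Sum over $j$, use $r\le\sqrt{Mn}$, and divide by $\sqrt{Mn}$. This proves (4.2).

*Step 4: iteration.* By (4.2) there is a constant $\Lambda_*$ with the following property. If $n\ge\ell^4$, $\Lambda_*\le\Lambda\le n$, $\lambda(n)\le\Lambda$, $M=\lceil\sqrt\Lambda\,\rceil$ and $Mn\le L^2$, then $\lambda(Mn)\le\Lambda^{1-\kappa/4}$.

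Start from $n_0=\Lambda_0=\ell^4$, noting that $\lambda(n_0)\le1+C\ell^2\le\Lambda_0$. Define
$$n_{i+1}=\lceil\sqrt{\Lambda_i}\,\rceil n_i,\qquad\Lambda_{i+1}=\max(\Lambda_*,\Lambda_i^{1-\kappa/4}).$$
Then $\lambda(n_i)\le\Lambda_i$ as long as $n_i\le L^2$. At the first $i$ with $\Lambda_i=\Lambda_*$, we have $n_i\le\ell^4\Lambda_0^{4/\kappa}\le\ell^{66d}\le N$. From then on $n_{i+1}/n_i$ is constant, and subadditivity covers the intermediate values of $n$. ∎

**Corollary 10.** Under (H2), the processes $X_{tN^2}/N$ are tight, and every limit point is continuous.

*Proof.* Let $\sigma\le TN^2$ be a stopping time and $\sigma'=\max(\lceil\sigma\rceil,t_0)$. The expected number of jumps of the tag in $[\sigma,\sigma']$ is $O(t_0)=o(N)$. The largest number of its jumps in a unit time interval, over $O(N^2)$ such intervals, is $O(\log N)$ in probability. Apply Proposition 9 at time $\sigma'$, and use (2.2) to remove the stopping. For all $\theta,\epsilon>0$ this gives
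$$
\limsup_N\sup_\sigma P\Big(\sup_{s\le\theta N^2}|X_{\sigma+s}-X_\sigma|>\epsilon N\Big)\le C\sqrt\theta/\epsilon .
$$
Aldous's criterion gives tightness. The rescaled jumps have size $O(1/N)$, so the limits are continuous. ∎

## 5. Forms on the space of environments

This section takes place on $\mathbb Z^d$, at a fixed density $\rho\in(0,1)$.

An *environment* is a configuration $\eta$ with $\eta(0)=1$. A *move* $e=(y,z)$ is a jump from $y$ to $y+z$, and has rate $c_e(\eta)=p(z)\eta(y)(1-\eta(y+z))$. Let $\eta^e$ be the resulting environment, recentred at the tag if $y=0$, and let $\bar e$ be the reverse move. The map $(\eta,e)\mapsto(\eta^e,\bar e)$ preserves the measure $c_e(\eta)\nu_\rho^*(d\eta)$.

A *form* is a function $\omega(\eta,e)$, defined when $c_e(\eta)>0$, with $\omega(\eta^e,\bar e)=-\omega(\eta,e)$. It is *local* if it vanishes for all but finitely many $e$ and depends on finitely many sites. Set
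$$
\langle\omega,\Psi\rangle_\rho=\tfrac12E_{\nu_\rho^*}\sum_ec_e\,\omega\,\Psi,\qquad\operatorname{div}\Psi=\sum_ec_e\Psi(\cdot,e),\qquad\mathrm d\phi(\eta,e)=\phi(\eta^e)-\phi(\eta).
$$
For local $\Psi$ we have $\langle\mathrm d\phi,\Psi\rangle_\rho=-E_{\nu^*_\rho}[\phi\operatorname{div}\Psi]$. The generator of the environment process is $\operatorname{div}\mathrm d$.

Let $\mathcal H_\rho$ be the Hilbert space of forms of finite norm, and $\mathcal P_\rho$ the closure of $\{\mathrm d\phi:\phi\text{ local}\}$. Define the vector-valued forms
$$Z(\eta,(y,z))=z\mathbf 1_{y=0},\qquad J(\eta,(y,z))=z.$$
The form $J$ has infinite norm, but it can be paired with local forms. We have
$$
\theta\cdot S(\rho)\theta=\operatorname{dist}(\theta\cdot Z,\mathcal P_\rho)^2,\qquad\langle J,Z\rangle_\rho=\langle Z,Z\rangle_\rho=(1-\rho)D.\tag{5.1}
$$

**Lemma 11.**

(a) There is a local vector-valued form $\Psi^0$, independent of $\rho$, with $\operatorname{div}\Psi^0=0$ and $\langle Z,\Psi^0\rangle_\rho=(1-\rho)D$. Consequently $S(\rho)\ge c(1-\rho)^2\,\mathrm{Id}$.

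(b) $\langle J,\mathrm d\phi\rangle_\rho=0$ for every local $\phi$.

*Proof.* (a) We have $\operatorname{div}Z=\frac12\sum_zzp(z)(\eta(-z)-\eta(z))$. For an edge $b=\{y,y'\}$ avoiding $0$, consider the form equal to $1$ on the jump $y\to y'$ and $-1$ on its reverse. Its divergence is $p_b(\eta(y)-\eta(y'))$. Join $-z$ to $z$ by a path avoiding $0$, and subtract the corresponding combination of such forms from $Z$. This gives $\Psi^0$. The bound on $S$ follows by pairing $\theta\cdot Z+\mathrm d\phi$ with $\theta\cdot\Psi^0$.

(b) Let $J_n$ be $J$ restricted to moves with both endpoints in $B_n=B(0,n)$. For large $n$, $\langle J,\mathrm d\phi\rangle_\rho=-E_{\nu^*_\rho}[\phi\operatorname{div}J_n]$. The quadratic terms cancel by symmetry of $p$, leaving
$$\operatorname{div}J_n=\sum_{y\in B_n}\eta(y)\sum_{y'\in B_n}(y'-y)p(y'-y).$$
The coefficients of the $\eta(y)$ sum to zero, and vanish unless $y$ is within distance $K$ of the boundary. So $\operatorname{div}J_n$ is centred and independent of $\phi$. ∎

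The next statement is a closed-form theorem of the type used in Varadhan's non-gradient method; compare [Q, LOV2]. We give a direct proof.

**Proposition 12.** If $\omega\in\mathcal H_\rho$ is orthogonal to every local divergence-free form, then $\omega\in\mathcal P_\rho$.

*Proof.* *Step 1: a potential.* Consider moves $e_1,\dots,e_n$ that return both the tag and the configuration to their starting values, for every $\eta$ in a cylinder set $C_0$. Let $C_k$ be the image of $C_0$ after $k$ moves, so that $C_n=C_0$. The formula
$$
c_e(\eta)\Psi(\eta,e)=\sum_k\big(\mathbf 1\{\eta\in C_{k-1},e=e_k\}-\mathbf 1\{\eta\in C_k,e=\bar e_k\}\big)
$$
defines a local divergence-free form. Its pairing with $\omega$ is the integral over $C_0$ of the sum of $\omega$ along the loop. We may shrink $C_0$ to any smaller cylinder, so that sum vanishes almost surely.

Hence, for $\nu_\rho$-almost every $\xi$, there is a function $\psi(x,\xi')$ whose increments along moves are given by $\omega$. It is defined on states in which $\xi'$ is a finite rearrangement of $\xi$. By Lemma 5 these states communicate, so $\psi$ is unique up to a constant. We use only its differences, which are translation covariant.

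Put $\tilde\psi(z,\xi)=\psi(\pi(z),\xi)$, with $\pi(z)$ the particle of $\xi$ nearest to $z$. Define
$$
\Gamma_z=\sum_{|j|\le K}|\tilde\psi(z+j,\xi)-\tilde\psi(z,\xi)|^2+\sum_b|\tilde\psi(z,\xi^b)-\tilde\psi(z,\xi)|^2 .
$$

*Step 2: $E_{\nu_\rho}[\Gamma_0/W_0]<\infty$.* Let $\mathsf e(x,\xi)=\xi(x)\sum_e(c_e\omega^2)(\tau_x\xi,e)$. Its expectation is $2\rho\|\omega\|^2$. Work on the event $R_0=R$.

Exchanges across edges that do not meet $B(0,R)$ leave $\pi(0)$ unchanged. Together they contribute at most $C\sum_{x\in B(0,R)}\mathsf e(x,\xi)$ to $\Gamma_0$.

By Lemma 5, each of the other $O(R^d)$ differences is a sum of $\omega$ along at most $CR$ moves in $B(0,CR)$. The square of each summand is at most $C\mathsf e(x,\xi^{b_1\cdots b_k})$, for one of at most $\exp(CR\log(R+1))$ choices of $(x,b_1,\dots,b_k)$. Since $\nu_\rho$ is invariant under exchanges,
$$E[\Gamma_0;R_0=R]\le\exp(CR\log(R+1))\,\|\omega\|^2.$$
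This is summable against $\exp(-R^{3/2})$.

*Step 3: subtracting a local average.* Let $\psi_n(x,\xi)$ be the average of $\tilde\psi(z,\xi)$ over $z\in B(x,n)$. Consider a move across an edge $b$ that displaces the tag from $0$ to $j$, where possibly $j=0$. The increment of $\psi_n$ is
$$
\operatorname*{avg}_{z\in B(j,n)}\big[\tilde\psi(z,\eta^b)-\tilde\psi(z,\eta)\big]+\operatorname*{avg}_{z\in B(0,n)}\big[\tilde\psi(z+j,\eta)-\tilde\psi(z,\eta)\big].\tag{5.2}
$$
Note that $EW_0<\infty$. By Cauchy–Schwarz and translation invariance, the first average has $L^1(\nu_\rho)$ norm at most $Cn^{-d/2}(EW_0)^{1/2}E[\Gamma_0/W_0]^{1/2}$, which tends to zero.

The summands of the second average are stationary and integrable, and their mean is additive in $j$. By the ergodic theorem this average converges to $\theta\cdot j$, for a deterministic $\theta\in\mathbb R^d$. So for each fixed move, (5.2) converges in probability to $\theta\cdot Z$.

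Let $G_n$ be the event that the average of $W^d$ over $B(0,2n)$ is at most $A$, with $A$ given by Lemma 3 for $\nu_\rho$. For large $n$ it depends only on the sites in $B(0,3n)$. Its complement has superpolynomially small probability. On $G_n$, Cauchy–Schwarz bounds the sum over all moves of the squares of (5.2) by
$$C\Big(\operatorname*{avg}_{B(0,2n)}W\Big)\Big(\operatorname*{avg}_{B(0,2n)}\Gamma/W\Big)\le C\operatorname*{avg}_{B(0,2n)}\Gamma/W,$$
which has bounded expectation.

Let $\phi_n(\eta)$ be $\mathbf 1_{G_n}$ times the truncation of $\psi(0,\eta)-\psi_n(0,\eta)$ to $[-n^2,n^2]$. Moves with both ends in $G_n$ contribute $O(1)$ to $\|\mathrm d\phi_n\|^2$. Moves with exactly one end in $G_n$ contribute at most $Cn^{d+4}\nu^*_\rho(G_n^c)=o(1)$. Thus $\mathrm d\phi_n$ is bounded in $\mathcal H_\rho$.

Also $E_{\nu^*_\rho}|\psi(0,\eta)-\psi_n(0,\eta)|\le Cn$, so the truncation is inactive with probability tending to one. For each move, $\mathrm d\phi_n$ therefore converges in probability to $\omega-\theta\cdot Z$. Being bounded, it converges weakly in $\mathcal H_\rho$.

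*Step 4: conclusion.* Local functions are dense in the Hilbert space $\{\phi\in L^2(\nu^*_\rho):\mathrm d\phi\in\mathcal H_\rho\}$ with its graph norm. Indeed, an element orthogonal to them is orthogonal in $L^2$ to $(1-\operatorname{div}\mathrm d)\phi'$ for every local $\phi'$, and so vanishes by (F3).

Hence $\mathrm d\phi_n\in\mathcal P_\rho$, and $\omega-\theta\cdot Z\in\mathcal P_\rho$. Pairing with $\Psi^0$ gives $(1-\rho)D\theta=0$, so $\theta=0$. ∎

## 6. Identification of the limit

Return to the torus process started from $\xi^N$. Pass to a subsequence along which $X_{tN^2}/N$ converges in law to a continuous process $x_t$.

Fix $s>0$. Let $\Phi$ be a continuous $[0,1]$-valued function of the rescaled positions at finitely many times in $[0,s]$. For $t\ge s$, and for states $a=(x,\xi)$ with the conserved number of particles, put
$$
\mathsf p_t(a)=E\big[\Phi;(X_{tN^2},\xi_{tN^2})=a\big],\qquad w_t(a)=N^{-d}\mu_{tN^2}(\xi),\qquad F^N_t=\mathsf p_t/w_t .
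$$
Here $x$ is a torus site, represented in $[-L/2,L/2)^d$.

Moves act on states through the environment $\tau_x\xi$. Write $\mathrm d_eU(a)=U(a^e)-U(a)$. The generator $\mathbf L=\sum_ec_e\mathrm d_e$ is symmetric for counting measure on states. Both $\mathsf p$ and $w$ solve $\partial_tU=N^2\mathbf LU$.

### Step 1: energy bound

Direct differentiation gives
$$
\frac d{dt}\sum_aw_t(F_t^N)^2=-\sum_{a,e}w_t\,c_e\,(N\mathrm d_eF_t^N)^2.\tag{6.1}
$$
The sum $\sum_aw_t(F^N_t)^2$ is largest when $\Phi=1$. In that case it equals $N^dE\sum_xP(X_{tN^2}=x\mid\xi_{tN^2})^2$, and by (6.1) it is nonincreasing for all $t>0$.

Restart the process at time $t_0$. At an integer time $n>t_0$, the probability $P(X_n=x\mid\xi_n)$ is a conditional expectation of the restarted posterior $q_{n-t_0}(x)$. Take $n=\lfloor sN^2\rfloor$. Jensen's inequality, Proposition 7 and (2.2) show that $\sum_aw_s(F_s^N)^2\le C_s$. By (6.1),
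$$
\sup_{t\ge s}\sum_aw_t(F_t^N)^2+\int_s^\infty\sum_{a,e}w_t\,c_e\,(N\mathrm d_eF_t^N)^2\,dt\le C_s.\tag{6.2}
$$

### Step 2: two-scale limits

Consider the measures $\mathfrak m^N=dt\sum_aw_t(a)\,\delta_{(x/N,\tau_x\xi)}$, with $\xi$ extended periodically. By Lemma 4 they converge vaguely, on $t>s$, to
$$\mathfrak m=\rho(t,u)\,dt\,du\,\nu^*_{\rho(t,u)}(d\eta).$$
By (6.2) and the Riesz representation theorem, along a further subsequence we have the vague limits
$$
F^N\mathfrak m^N\to F\,\mathfrak m,\qquad c_e\,N\mathrm d_eF^N\,\mathfrak m^N\to c_e\,\omega(\cdot,e)\,\mathfrak m\quad\text{for every }e.
$$
Both $F^2$ and $\sum_ec_e\omega^2$ are locally $\mathfrak m$-integrable. We pair $\omega$ only with forms, so we may replace it by its antisymmetric part. Then $\omega(t,u)\in\mathcal H_{\rho(t,u)}$ for almost every $(t,u)$.

Put $\gamma=\log\frac\rho{1-\rho}$. We claim that for each fixed $e=(y,z)$, on $\{c_e>0\}$,
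$$
\frac{N\mathrm d_e\mathsf p}{w}=N\mathrm d_eF^N+F^N\,z\cdot\nabla\gamma+o(1)\quad\text{in }L^1_{\rm loc}(\mathfrak m^N).\tag{6.3}
$$

To prove this, let $b=\{x+y,x+y+z\}$ and $\chi=\bar\mu(\xi^b)/\bar\mu(\xi)$, at time $tN^2$. By Section 2.1, $N(\chi-1)\to z\cdot\nabla\gamma$ locally uniformly. Write $w(a^e)=\chi w(a)+\varepsilon$. Then $\varepsilon=N^{-d}\bar\mu(\xi^b)(f(\xi^b)-f(\xi))$, and
$$
\mathrm d_e\mathsf p=\chi w\,\mathrm d_eF^N+(\chi-1)wF^N+F^N(a^e)\,\varepsilon .
$$
It remains to bound the last term. With $\beta=\sqrt{\bar\mu(\xi)}\,\big|\sqrt{f(\xi^b)}-\sqrt{f(\xi)}\big|$, we have
$$
F^N(a^e)|\varepsilon|\le CN^{-d/2}\beta\Big[F^N(a^e)\sqrt{w(a^e)}+\big(F^N(a)+|\mathrm d_eF^N(a)|\big)\sqrt{w(a)}\Big].
$$
By (6.2), the square of the bracket has bounded $\int_s^Tdt\sum_a$. By Lemma 4, $\int_s^Tdt\sum_a\beta^2=o(N^{d-2})$. Cauchy–Schwarz gives $N\int_s^Tdt\sum_aF^N(a^e)|\varepsilon|=o(1)$, which proves (6.3).

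In particular, $\mathrm d_e\mathsf p$ has locally total mass $O(1/N)$. So $F\mathfrak m$ is invariant under exchanges across edges that avoid the origin. These exchanges generate all finite permutations of $\mathbb Z^d\setminus\{0\}$. By the Hewitt–Savage law, $F=F(t,u)$ does not depend on $\eta$.

Below, $G,G'\in C_c^\infty((s,\infty)\times\mathbb R^d)$, double integrals are in $dt\,du$, and brackets are taken at density $\rho(t,u)$. For every local form $\Psi$, (6.3) gives
$$
\frac N2\int dt\sum_{a,e}c_e\,\mathrm d_e\mathsf p\;G(t,x/N)\,\Psi(\tau_x\xi,e)\longrightarrow\iint\rho\,G\,\langle\omega+F\nabla\gamma\cdot J,\Psi\rangle.\tag{6.4}
$$

### Step 3: the structure of $\omega$

Let $\Psi$ be local and divergence-free. Then $\sum_{a,e}c_e\,\mathrm d_e(\mathsf pG)\,\Psi=0$. We have
$$\mathrm d_e(\mathsf pG)=G\,\mathrm d_e\mathsf p+(\mathsf p+\mathrm d_e\mathsf p)\,\mathrm d_eG,\qquad N\mathrm d_eG=\nabla G\cdot Z+O(1/N).$$
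Put $V=\rho\langle Z,\Psi\rangle$, a smooth vector field. Multiply the identity by $N/2$, integrate in time, and use (6.4):
$$
\iint\rho\,G\,\langle\omega+F\nabla\gamma\cdot J,\Psi\rangle+\iint F\,\nabla G\cdot V=0.
$$
The same computation applies with $w$ in place of $\mathsf p$, that is, with $F^N\equiv1$ and $\omega=0$, because only local bounds were used. It shows that $\rho\langle\nabla\gamma\cdot J,\Psi\rangle=\nabla\cdot V$. Substituting this back gives
$$\iint\rho\,G\,\langle\omega,\Psi\rangle=-\iint F\,\nabla\cdot(GV).$$
In other words, $\langle\omega,\Psi\rangle=\nabla F\cdot\langle Z,\Psi\rangle$ as distributions.

Taking $\Psi=\Psi^0$ shows that $\nabla F\in L^2_{\rm loc}$. The space of local divergence-free forms has a countable basis and does not depend on $\rho$. So Proposition 12 applies for almost every $(t,u)$, and gives
$$
\omega-\nabla F\cdot Z\in\mathcal P_\rho.\tag{6.5}
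$$

### Step 4: the equation

Let $\phi$ be local, and test $\partial_t\mathsf p=N^2\mathbf L\mathsf p$ against $U=G(t,x/N)+N^{-1}G'(t,x/N)\phi(\tau_x\xi)$:
$$
\int dt\sum_a\mathsf p\,\partial_tU=\frac{N^2}2\int dt\sum_{a,e}c_e\,\mathrm d_e\mathsf p\;\mathrm d_eU .
$$
Only finitely many $e$ contribute, and $N\mathrm d_eU=\nabla G\cdot Z+G'\mathrm d\phi+O(1/N)$. By (6.4),
$$
\iint\rho F\,\partial_tG=\iint\rho\,\big\langle\omega+F\nabla\gamma\cdot J,\ \nabla G\cdot Z+G'\mathrm d\phi\big\rangle.\tag{6.6}
$$

First take $G=0$. By Lemma 11(b), $\omega\perp\mathcal P_\rho$ almost everywhere. With (6.5), this means that $\omega$ is the projection of $\nabla F\cdot Z$ onto $\mathcal P_\rho^\perp$. By (5.1), $\langle\omega,Z\rangle=S(\rho)\nabla F$.

Now take $G'=0$, and use (5.1) together with $\rho(1-\rho)\nabla\gamma=\nabla\rho$:
$$
\iint\rho F\,\partial_tG=\iint\nabla G\cdot\big(\rho S(\rho)\nabla F+FD\nabla\rho\big)=-\iint\rho F\,\mathcal A_tG .
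$$
The last step is an integration by parts, justified by (F3).

By the definition of $F$, tightness, and $L/N\to\infty$, the measure $\rho F\,dt\,du$ equals $E[\Phi;x_t\in du]\,dt$. Therefore
$$
E\Big[\Phi\int_s^\infty(\partial_t+\mathcal A_t)G(t,x_t)\,dt\Big]=0 .
$$
Since $s$, $\Phi$ and $G$ are arbitrary and the paths are continuous, $x$ solves the martingale problem for $\mathcal A_t$ on $t>0$.

## 7. Uniqueness and proof of Theorem 1

It remains to prove uniqueness in law. This needs an argument, because $\rho_0$ is only measurable and the drift may be singular at $t=0$.

By (H1) and (H2), $\delta\le\rho\le1-\delta$. The heat equation gives $|\nabla^k\rho(t,\cdot)|\le C_kt^{-k/2}$. By (F3) and Lemma 11(a), $\mathcal A_t$ is uniformly elliptic, its coefficients are smooth for $t>0$, and its drift is bounded by $Ct^{-1/2}$. The martingale problem is thus well posed from every positive time. Every continuous solution with $x_0=0$ satisfies $E|x_t|\le C\sqrt t$.

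For $k\in\mathbb Z$ put $Y_k=2^{-k}x_{4^k}$. This is a Markov chain whose kernels $P_k$ are the same for all solutions, and
$$
\sup_kE|Y_k|<\infty,\qquad\int|y'|\,P_k(y,dy')\le\tfrac12|y|+C .
$$

After parabolic rescaling, the operators on $[4^k,4^{k+1}]$ are in divergence form with a drift, with ellipticity and drift bounds independent of $k$. On a bounded time interval, the fundamental solution of such an operator has a Gaussian lower bound depending only on those bounds [A]. So for every $R$ there is $c_R>0$ such that $P_k(y,\cdot)$ dominates $c_R$ times Lebesgue measure on the unit ball, for all $k$ and all $|y|\le R$.

By Harris's theorem in the form of [HM, Theorem 1.3], these drift and minorization bounds give $\beta>0$ and $\vartheta<1$, depending only on their constants, with the following property. Every $P_k$ contracts the distance $\int(1+\beta|y|)\,d|\mu-\mu'|$ between probability measures by the factor $\vartheta$.

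For two solutions, the distance between the laws of $Y_k$ is therefore at most $C\vartheta^{k-j}$ for every $j<k$. Letting $j\to-\infty$ shows that it is zero. Well-posedness from positive times, and continuity at $0$, now give uniqueness in law.

By Corollary 10 the rescaled trajectories are tight. By Section 6 every limit point is a solution, and there is only one solution. With the reduction in Section 2.1, this proves Theorem 1. ∎
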